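\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\Ric{{\rm Ric}}
\def\scal{{\rm scal}}
\def\Re{{\rm Re}}
\def\SU{{\rm SU}}
\def\Spin{{\rm Spin}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Special holonomy near singular Calabi-Yau spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact space with isolated conical singularities whose smooth part has a parallel spinor and no parallel vector field, for instance a nodal quintic threefold with its Ricci-flat K\"ahler metric. Let $M$ be a closed spin manifold of nonnegative scalar curvature containing an approximate copy of a large compact subset of $X^{reg}$, with the same spin structure. We prove that $M$ is Ricci-flat and has special holonomy. Nothing is assumed about the rest of $M$. In particular, every Ricci-flat spin $6$-manifold that is Gromov-Hausdorff close to a nodal quintic is Calabi-Yau. Under a Ricci curvature bound we obtain the same conclusion near Calabi-Yau varieties of holonomy $\SU(m)$ with arbitrary canonical singularities, near $G_2$-orbifolds, and near arbitrary non-collapsed limits of holonomy $\Spin(7)$. Thus no desingularization of these spaces that respects their spin structure can produce a Ricci-flat manifold of generic holonomy.
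\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and background}

\begin{defi}\label{d:conifold}
A \emph{special holonomy conifold} is a connected Riemannian spin manifold $(U,g_0)$ of real dimension $n\geq 3$ with the following properties.

(1) The complement of some compact set is a finite, possibly empty, union of ends $(0,1)\times Y$, with $Y$ closed, on which $g_0$ is uniformly equivalent to a cone metric $dr^2+r^2g_Y$.

(2) $U$ has a non-zero parallel spinor and no non-zero parallel vector field.

We write $P$ for the space of parallel spinors, and $G\subset\Spin(n)$ for the subgroup that fixes every element of $P$ at a base point.
\end{defi}

Such a metric is Ricci-flat. Closed manifolds and orbifolds with isolated singular points give examples, with $G$ equal to $\SU(m)$, ${\rm Sp}(k)$, $G_2$ or $\Spin(7)$. Hein and Sun \cite{HS} found the first examples that are not orbifolds. They showed that the singular Calabi-Yau metric \cite{EGZ} on a nodal hypersurface of degree $m+2$ in $\P^{m+1}$, and on many other varieties, is asymptotic to a cone at each singular point. Their theorem was extended in \cite{Zh}.

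These spaces lie on the boundary of the set of closed Ricci-flat manifolds, and one would like to know which smooth Ricci-flat manifolds lie near them. The known ones are K\"ahler: they come from smoothings and crepant resolutions. Whether there are others is tied to the old question \cite{Besse} of whether any closed Ricci-flat manifold has generic holonomy. Conifolds are a natural place to look for one. Indeed, Dymarsky and Kuperstein \cite{DK} found numerically a family of non-K\"ahler Ricci-flat metrics on $T^*S^3$ asymptotic to the $3$-dimensional node, and one could try to glue these in.

Near a \emph{smooth} special holonomy metric the answer is known. Nearby Ricci-flat metrics again have special holonomy \cite{Wang,No,AKWW}, and by a theorem of Dai-Wang-Wei \cite{DWW} so do nearby metrics of nonnegative scalar curvature; see also \cite{Ha}. The proofs use the unobstructedness of the moduli space and the implicit function theorem. They give neighborhoods that shrink to nothing as the metric degenerates. Near singular spaces, the results we know of concern orbifolds, mostly in dimension $4$, and rest on a detailed analysis of the bubbles \cite{Bi,BK,Oz}.

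When the index of the Dirac operator is non-zero, the Lichnerowicz formula gives another approach. This is of no use for Calabi-Yau threefolds or $G_2$-manifolds. There is no index obstruction in dimensions $6$ and $7$, and every closed simply connected spin manifold of these dimensions has a metric of positive scalar curvature \cite{GL}.

\subsection{Main theorem}

Recall Perelman's functional
$$\lambda(g)=\inf\left\{\int_M 4|du|^2+\scal_g\,u^2:\int_M u^2=1\right\}.$$
It is nonnegative if $\scal_g\geq 0$, and in particular if $g$ is Ricci-flat. All manifolds are connected.

\begin{thm}\label{t:main}
Let $(U,g_0)$ be a special holonomy conifold. There exist a compact domain $K\subset U$ and $\epsilon>0$ with the following property. Let $(M,g)$ be a closed spin manifold of the same dimension with $\lambda(g)\geq 0$. Suppose that there is an embedding $\iota:K\to M$ that preserves the spin structures and satisfies
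$$\|\iota^*g-g_0\|_{C^1(K)}<\epsilon.$$
Then the space of parallel spinors of $(M,g)$ has the same dimension as $P$. In particular $g$ is Ricci-flat. Its holonomy group is conjugate to a subgroup of $G$.
\end{thm}

There is no hypothesis on the topology, the volume or the diameter of $M\setminus\iota(K)$. If $H^1(U;\Z_2)=0$, then the condition on spin structures holds automatically after orienting $M$ suitably, because $K$ can be taken to be a deformation retract of $U$. Some such condition is necessary: Brendle and Kapouleas \cite{BK} constructed metrics of positive scalar curvature that converge to $T^4/\Z_2$, by gluing in Eguchi-Hanson spaces of both orientations.

\begin{cor}\label{c:nodal}
Let $X\subset\P^{m+1}$, $m\geq 3$, be a nodal hypersurface of degree $m+2$ with its singular Calabi-Yau metric. Every closed Ricci-flat spin manifold of dimension $2m$ that is sufficiently Gromov-Hausdorff close to $X$ is K\"ahler, with holonomy contained in $\SU(m)$.
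\end{cor}

So the metrics of \cite{DK} never occur as bubbles of closed Ricci-flat spin manifolds converging to a nodal quintic. Theorem \ref{t:main} also shows that no spin Einstein manifold of positive scalar curvature is close to $X$. Likewise, since compact ancient Ricci flows have $\scal\geq 0$, no non-static one on a spin manifold converges to $X^{reg}$ in $C^1_{loc}$ as $t\to-\infty$.

If the Ricci curvature is bounded, we can allow non-isolated singularities.

\begin{thm}\label{t:limit}
Let $(M_i,g_i)$ be closed spin $n$-manifolds with $|\Ric|\leq 1$ and $\lambda(g_i)\geq 0$ that converge in the Gromov-Hausdorff sense to a compact space $X$ of dimension $n$. Assume one of the following.

{\rm (a)} $X$ is a complex projective variety of dimension $m\geq 2$ with canonical singularities and trivial canonical bundle. It carries the singular Calabi-Yau metric of an ample class, and $U=X^{reg}$ has holonomy $\SU(m)$.

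{\rm (b)} $X$ is a Riemannian orbifold whose smooth part $U$ has a non-zero parallel spinor and no non-zero parallel vector field.

{\rm (c)} $n$ is even, the regular set $U$ of $X$ has a non-zero parallel spinor, and all its parallel spinors have the same chirality. The singularities of $X$ are arbitrary.

Assume also that the spin structures of the $M_i$ induce the given one on $U$, which is automatic if $H^1(U;\Z_2)=0$. Then the conclusions of Theorem \ref{t:main} hold for $(M_i,g_i)$ for all large $i$.
\end{thm}

Case (c) includes the holonomy groups $\SU(2k)$, ${\rm Sp}(k)$ and $\Spin(7)$. It follows from the usual pairing of eigenspinors of opposite chirality. The substance of the theorem is in (a) with $m$ odd and in (b), which includes $G_2$-orbifolds.

The mechanism behind these results also gives an inequality that needs no non-collapsing.

\begin{thm}\label{t:gap}
There is a constant $c(n)>0$ with the following property. Let $M$ be a closed spin $n$-manifold with $\Ric\geq 0$ and vanishing first Betti number. Let $\nu$ be the smallest positive eigenvalue of the Hodge Laplacian on forms of all degrees. Then every non-zero eigenvalue $\mu$ of the Dirac operator satisfies $|\mu|\geq c(n)\sqrt{\nu}$.
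\end{thm}

\subsection{Outline of proof}

Cutting off a parallel spinor of $U$ shows that the Dirac operator $D$ of $M$ has very small eigenvalues. If one of them is zero, then the Lichnerowicz formula gives a parallel spinor, as in Witten's proof of the positive mass theorem \cite{Wi,Na}. The problem is to show that a small eigenvalue is \emph{exactly} zero.

Consider the case $n=7$, and suppose that $\psi$ is a real eigenspinor of unit length with eigenvalue $\mu$. It defines a $3$-form $\varphi$, and $\ip{D\psi}{\psi}\,dV$ is a constant multiple of $\varphi\wedge d\varphi$. This relation is well known \cite{ACFH}, and physicists use such integrals as superpotentials \cite{BW,GLMW}. Our observation is that for every \emph{closed} $3$-form $\beta$,
$$|\mu|\,{\rm Vol}(M)\leq C\left|\int_M(\varphi-\beta)\wedge d\varphi\right|\leq C\|\varphi-\beta\|\,\|\nabla\psi\|\leq C\|\varphi-\beta\|\,|\mu|\,{\rm Vol}(M)^{1/2}.$$
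The last step uses $\lambda(g)\geq 0$. Both sides are linear in $|\mu|$. Hence $\mu=0$ as soon as $\varphi$ is $L^2$-close to some closed form, and no rate of convergence is needed. Near a conical point every parallel form has a small primitive, so $\beta$ can be chosen to vanish near the singularities. Then $\beta$ extends by zero to $M$, whatever has been glued in.

In Section \ref{s:identity} we prove a version of this identity in all dimensions and deduce Theorem \ref{t:gap}. Theorem \ref{t:main} is proved in Section \ref{s:conical}. There the eigenspinors may live mostly outside $\iota(K)$, and there may be arbitrarily many small eigenvalues. We deal with this by applying the identity to a suitable positive combination of eigenspinors. In Section \ref{s:general} we construct closed forms across non-isolated singularities and prove Theorem \ref{t:limit}. Section \ref{s:discussion} lists what we have not been able to prove.

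\section{Spinors and differential forms}\label{s:identity}

This section contains the two facts about spinors that we need. Lemma \ref{l:coercive} is the only place where the hypothesis $\lambda\geq 0$ enters. Lemma \ref{l:identity} expresses $\ip{D\psi}{\psi}$ in terms of differential forms. We use complex spinors, and Hermitian products are linear in the first slot. Clifford multiplication by a vector is skew-adjoint, with $e_j^2=-1$. Unlabeled norms $\|\cdot\|$ are $L^2$ norms. See \cite{LM} for background.

\subsection{The Lichnerowicz formula}

\begin{lem}\label{l:coercive}
If $(M,g)$ is a closed spin $n$-manifold with $\lambda(g)\geq 0$, then every spinor satisfies
\begin{equation}\label{e:coercive}
\|\nabla\psi\|^2\leq(2n+1)\|D\psi\|^2.
\end{equation}
In particular, harmonic spinors are parallel.
\end{lem}

\begin{proof}
The Lichnerowicz formula and the definition of $\lambda$, applied to $u=|\psi|$, give
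$$\int|D\psi|^2=\int|\nabla\psi|^2+\tfrac14\scal\,|\psi|^2\geq\int|\nabla\psi|^2-|d|\psi||^2.$$
At almost every point, choose an orthonormal frame in which $d|\psi|$ is a multiple of $e^1$, and put $w^2=\sum_{j\geq 2}|\nabla_j\psi|^2$. Since $|d|\psi||\leq|\nabla_1\psi|$, we get $\int w^2\leq\|D\psi\|^2$. Also $e_1\nabla_1\psi=D\psi-\sum_{j\geq 2}e_j\nabla_j\psi$, so $|\nabla_1\psi|^2\leq n(|D\psi|^2+w^2)$. These two estimates imply \eqref{e:coercive}.
\end{proof}

\subsection{The forms associated with a spinor}

For an increasing multi-index $I$, let $e_I$ and $e^I$ be the corresponding Clifford and exterior products of the elements of an orthonormal frame. Define
$$b(\psi)=\sum_I\ip{\psi}{e_I\psi}\,e^I=b_0+b_1+\cdots+b_n,$$
where $b_k$ has degree $k$. If $|I|=k$, then $e_I^*=(-1)^{k(k+1)/2}e_I$. So $b_k$ is real for $k\equiv 0,3$ mod $4$ and imaginary for $k\equiv 1,2$ mod $4$. We have
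\begin{equation}\label{e:B}
\nabla b(\psi)=B(\psi,\nabla\psi)
\end{equation}
for a universal real-bilinear map $B$. In particular $b(\psi)$ is parallel if $\psi$ is.

\begin{lem}\label{l:identity}
Let $\kappa=2^{\lceil n/2\rceil}$. Then every spinor satisfies, pointwise,
\begin{equation}\label{e:identity}
\Re\sum_{k\ {\rm odd}}\big(\ip{db_k}{b_{k+1}}+\ip{d^*b_{k+1}}{b_k}\big)
=\kappa\,\Re\Big(|\psi|^2\ip{D\psi}{\psi}+\sum_j\ip{\psi}{\nabla_j\psi}\ip{e_j\psi}{\psi}\Big).
\end{equation}
\end{lem}

\begin{proof}
For $n$ even, the $e_I$ form an orthogonal basis of the endomorphisms of the spinor space. For $n$ odd, they run twice through such a basis, up to factors of modulus $1$. Expanding the endomorphism $\xi\mapsto\ip{\xi}{\psi'}\psi$ gives the Fierz identity
$$\sum_I\ip{\psi}{e_I\psi'}\,e_I\xi=\kappa\ip{\xi}{\psi'}\psi.$$
Letting forms act by Clifford multiplication, we obtain
$$(\nabla_jb)\cdot\psi=\kappa\big(|\psi|^2\nabla_j\psi+\ip{\psi}{\nabla_j\psi}\psi\big).$$
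By the definition of $b$, every form $\gamma$ satisfies $\ip{\gamma}{b}=\ip{\gamma\cdot\psi}{\psi}$. Apply this to $\gamma=(d+d^*)b=\sum_je_j\cdot\nabla_jb$. Then
$$\ip{(d+d^*)b}{b}=\kappa\Big(|\psi|^2\ip{D\psi}{\psi}+\sum_j\ip{\psi}{\nabla_j\psi}\ip{e_j\psi}{\psi}\Big).$$
If $k$ is even, then one of $b_k,b_{k+1}$ is real and the other is imaginary. Those terms disappear when we take real parts.
\end{proof}

If $M$ is closed and $D\psi=\mu\psi$, then integrating \eqref{e:identity} by parts gives
\begin{equation}\label{e:integrated}
|\mu|\int|\psi|^4\leq C\sum_{k\ {\rm odd}}\left|\int\ip{db_k}{b_{k+1}}\right|+C\int|\psi|\,|b_1|\,|\nabla\psi|,
\end{equation}
with $C=C(n)$. If in addition $\Ric\geq-g$, ${\rm diam}(M)\leq R$ and $|\mu|\leq 1$, then $\Delta|\psi|\geq-C(n)|\psi|$ by the Lichnerowicz formula and Kato's inequality. Moser iteration with the Sobolev inequality of \cite{Ga} then gives
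\begin{equation}\label{e:moser}
\sup|\psi|^2\leq\frac{C(n,R)}{{\rm Vol}(M)}\int|\psi|^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:gap}]
Scale $M$ to have diameter $1$, and normalize the measure to have mass $1$. Then $\nu\leq C(n)$ by Cheng's upper bound for the first eigenvalue on functions \cite{Cheng}. So we may assume that $0<|\mu|\leq 1$. Let $\psi$ be an eigenspinor with $\|\psi\|=1$. By \eqref{e:coercive}, \eqref{e:B} and \eqref{e:moser}, we have $|\psi|\leq C$ and $\|\nabla\psi\|+\|\nabla b\|\leq C|\mu|$.

Only the exact part of $b_{k+1}$ contributes to $\int\ip{db_k}{b_{k+1}}$, and its norm is at most $\nu^{-1/2}\|d^*b_{k+1}\|$. Since there are no harmonic $1$-forms, $\|b_1\|\leq\nu^{-1/2}(\|db_1\|+\|d^*b_1\|)$. Finally $\int|\psi|^4\geq 1$. Thus \eqref{e:integrated} gives $|\mu|\leq C\mu^2\nu^{-1/2}$.
\end{proof}

\section{Conical singularities}\label{s:conical}

In Section \ref{ss:forms} we approximate the parallel forms of a conifold by closed forms of compact support. In Section \ref{ss:almost} we reduce Theorem \ref{t:main} to the statement that eigenspinors with small non-zero eigenvalue are invisible from $U$. This reduction will be used again in Section \ref{s:general}. In Section \ref{ss:invisible} we prove the statement.

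\subsection{Parallel forms on a conifold}\label{ss:forms}

Let $(U,g_0)$ be a special holonomy conifold. It has finite volume. Let $\chi_s$ be a radial cut-off function that vanishes for $r\leq s$, equals $1$ outside $\{r<2s\}$, and satisfies $|d\chi_s|\leq C/s$. Since $n\geq 3$,
\begin{equation}\label{e:cutoff}
\|d\chi_s\|\to 0\quad\text{as }s\to 0.
\end{equation}

\begin{lem}\label{l:closed}
Every parallel form $\gamma$ of degree $k\geq 1$ on $U$ is an $L^2$-limit of continuous, weakly closed forms of compact support.
\end{lem}

\begin{proof}
On each end write $\gamma=\gamma_0(r)+dr\wedge\gamma_1(r)$, where $\gamma_0,\gamma_1$ are families of forms on $Y$. As $\gamma$ is bounded, $|\gamma_0|_{g_Y}\leq Cr^k$ and $|\gamma_1|_{g_Y}\leq Cr^{k-1}$. As $\gamma$ is closed, $\gamma_0(r)-\gamma_0(r')=d_Y\int_{r'}^r\gamma_1$. Let $r'\to 0$. We find that $\theta=\int_0^r\gamma_1$ is continuous, that $d\theta=\gamma$ weakly, and that $|\theta|_{g_0}\leq Cr$. The forms
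$$\gamma-d((1-\chi_s)\theta)=\chi_s\gamma+d\chi_s\wedge\theta$$
are closed, compactly supported, and bounded independently of $s$. They agree with $\gamma$ outside $\{r<2s\}$.
\end{proof}

Degree $0$ has to be treated separately, and the next lemma will serve this purpose.

\begin{lem}\label{l:div}
If $W\in W^{1,1}_{loc}$ is a vector field on $U$ with $\nabla W\in L^2(U)$, then $\int_U{\rm div}\,W=0$.
\end{lem}

\begin{proof}
Put $W_R=W/\max\{1,|W|/R\}$. Then $|W_R|\leq R$ and $|\nabla W_R|\leq|\nabla W|$. By \eqref{e:cutoff},
$$\int{\rm div}\,W_R=-\lim_{s\to 0}\int d\chi_s(W_R)=0.$$
Now let $R\to\infty$ and use dominated convergence.
\end{proof}

\subsection{Almost parallel spinors}\label{ss:almost}

In this subsection we assume only that $(U,g_0)$ is a connected spin manifold of finite volume, that $P\neq 0$, and that $U$ has cut-off functions as in \eqref{e:cutoff}. By this we mean compactly supported functions with values in $[0,1]$ that are eventually equal to $1$ on each compact set and whose differentials tend to $0$ in $L^2$.

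Let $(M_i,g_i)$ be closed spin manifolds with $\lambda(g_i)\geq 0$. Let $K_i$ be compact domains that exhaust $U$, embedded in $M_i$ compatibly with the spin structures, and suppose that $g_i\to g_0$ in $C^1_{loc}(U)$. We identify the spinor bundles of $g_i$ and $g_0$ over $K_i$ isometrically as in \cite{BG}. The Clifford multiplications then converge, and the difference of the connections $\nabla^i-\nabla^0$ tends to $0$, locally uniformly on $U$. We write $D$ for the Dirac operator of $M_i$. Norms $\|\cdot\|$ of spinors on $M_i$ are taken over the whole of $M_i$.

Give $P$ the pointwise inner product. Fix $\zeta\in C_c^\infty(U)$ with $\zeta\geq 0$ and $\int\zeta\,dV_0=1$. For a spinor $\psi$ on $M_i$, define its \emph{local value} $\ell\psi\in P$ by
$$\ip{\ell\psi}{p}=\int\zeta\ip{\psi}{p}\,dV_0\quad\text{for all }p\in P.$$
The operators $\ell:L^2(M_i)\to P$ are uniformly bounded and have rank at most $\dim P$. Hence there is a constant $C$, independent of $i$, such that
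\begin{equation}\label{e:HS}
\sum_a|\ell\phi_a|^2\leq C
\end{equation}
for every orthonormal family $\{\phi_a\}$ in $L^2(M_i)$.

\begin{lem}\label{l:poincare}
For every compact $K\subset U$ there exist $C_K$ and $\eta_i\to 0$ such that, for $i$ large, all spinors on $M_i$ satisfy
$$\|\psi-\ell\psi\|_{W^{1,2}(K)}\leq C_K\|D\psi\|+\eta_i|\ell\psi|.$$
\end{lem}

\begin{proof}
Enlarge $K$ to a connected smooth domain containing ${\rm supp}\,\zeta$. The space of $g_0$-parallel spinors on $K$ is finite-dimensional and decreases as $K$ grows, so we may assume that it equals $P$. Rellich's lemma then gives $\|\psi-\ell\psi\|_{W^{1,2}(K)}\leq C\|\nabla^0\psi\|_{L^2(K)}$. By \eqref{e:coercive},
$$\|\nabla^0\psi\|_{L^2(K)}\leq C\|D\psi\|+o(1)\big(\|\psi-\ell\psi\|_{L^2(K)}+|\ell\psi|\big).$$
The middle term can be absorbed for $i$ large.
\end{proof}

Let $\{\phi_a\}$ now be an orthonormal basis of eigenspinors on $M_i$, with eigenvalues $\mu_a$. We suppress the dependence on $i$.

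\begin{lem}\label{l:reduction}
Suppose that for every sequence $\epsilon_i\to 0$,
\begin{equation}\label{e:invisible}
\lim_{i\to\infty}\sum_{0<|\mu_a|\leq\epsilon_i}|\ell\phi_a|^2=0.
\end{equation}
Then, for $i$ large, $\ell$ maps the space of parallel spinors of $M_i$ isomorphically onto $P$, and the holonomy group of $M_i$ is conjugate to a subgroup of $G$.
\end{lem}

\begin{proof}
Fix $p\in P$. By a diagonal argument there are cut-off functions $\chi_i$, supported in $K_i$ and equal to $1$ on ${\rm supp}\,\zeta$, such that $\xi_i=\chi_ip$ satisfies $\|\xi_i\|\leq C$ and $\|D\xi_i\|\to 0$. Note that $\ell\xi_i=p$. Choose $\epsilon_i\to 0$ with $\|D\xi_i\|/\epsilon_i\to 0$. Write $\xi_i=\xi_i^0+\xi_i'+\xi_i''$ according to the three ranges $\mu=0$, $0<|\mu|\leq\epsilon_i$, and $|\mu|>\epsilon_i$. Then $\|\xi_i''\|\to 0$. Also $\ell\xi_i'\to 0$, by \eqref{e:invisible} and Cauchy-Schwarz. So $\ell\xi_i^0\to p$.

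Applying this to a basis of $P$ shows that $\ell:\ker D\to P$ is onto for $i$ large. By Lemma \ref{l:coercive}, $\ker D$ is the space of parallel spinors. By Lemma \ref{l:poincare}, a parallel spinor with $\ell\psi=0$ vanishes on an open set, hence everywhere. So $\ell$ is an isomorphism.

Let $p_1,\dots,p_N$ be a basis of $P$. By Lemma \ref{l:poincare}, the parallel spinors $\ell^{-1}p_1,\dots,\ell^{-1}p_N$ converge to $p_1,\dots,p_N$ in $L^2_{loc}(U)$. So at a suitable point the first tuple is arbitrarily close to the second. The holonomy group of the spinor bundle of $M_i$ fixes the first tuple. By the slice theorem for the compact group $\Spin(n)$, the stabilizer of a tuple close to $(p_1,\dots,p_N)$ is conjugate to a subgroup of the stabilizer $G$ of $(p_1,\dots,p_N)$.
\end{proof}

\subsection{Small eigenvalues are invisible}\label{ss:invisible}

We keep the notation of Section \ref{ss:almost}, and assume again that $U$ is a special holonomy conifold. The following is the key step. Notice that it requires no bound on $\|\psi_i\|$.

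\begin{prop}\label{p:key}
Let $\psi_i$ be spinors on $M_i$ such that $\ell\psi_i\to p$ and $0<\delta_i=\|D\psi_i\|\to 0$. Suppose that $D\psi_i/\delta_i$ converges weakly in $L^2_{loc}(U)$ to $\sigma$. Then
$$\Re\int_U\ip{\sigma}{p}=0.$$
\end{prop}

\begin{proof}
We may assume that $p\neq 0$. By Lemma \ref{l:poincare}, $\psi_i\to p$ strongly in $L^2_{loc}(U)$. By \eqref{e:coercive}, $T_i=\nabla^i\psi_i/\delta_i$ is bounded in $L^2(M_i)$. After passing to a subsequence, $T_i$ converges weakly in $L^2_{loc}(U)$ to some $T\in L^2(U)$, and $\sigma=\sum_je_j\cdot T(e_j)$.

Let $b^i=b(\psi_i)$, computed with respect to $g_i$. By \eqref{e:B},
\begin{equation}\label{e:weak}
\delta_i^{-1}\nabla^ib^i=B(\psi_i,T_i)\longrightarrow B(p,T)\quad\text{weakly in }L^1_{loc}(U).
\end{equation}
The limit lies in $L^2(U)$ because $|p|$ is constant. Hence $\delta_i^{-1}db^i_k$ and $\delta_i^{-1}d^*b^i_{k+1}$ converge weakly in $L^1_{loc}$ to forms $\alpha_{k+1},\alpha_k'\in L^2(U)$. These are obtained from $B(p,T)$ by skew-symmetrization and by contraction.

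Now \eqref{e:identity} is an algebraic identity in the values of $\psi$ and $\nabla\psi$ at a point, so it holds for the pair $(p,T)$. The form $b_1(p)$ is parallel, hence zero. Therefore
\begin{equation}\label{e:limit}
\Re\sum_{k\ {\rm odd}}\big(\ip{\alpha_{k+1}}{b_{k+1}(p)}+\ip{\alpha_k'}{b_k(p)}\big)=\kappa|p|^2\,\Re\ip{\sigma}{p}.
\end{equation}
It suffices to show that each term on the left has integral zero. There are three cases.

$\bullet$ \emph{The terms containing $\alpha_k'$.} Let $\beta$ be a continuous closed $k$-form of compact support in $U$. Then $\int\ip{d^*b^i_{k+1}}{\beta}_{g_i}dV_i=0$ for $i$ large, since $\beta$ is closed regardless of the metric. Dividing by $\delta_i$ and passing to the limit gives $\int\ip{\alpha_k'}{\beta}=0$. As $k\geq 1$ and $\alpha_k'\in L^2(U)$, Lemma \ref{l:closed} allows us to let $\beta\to b_k(p)$.

$\bullet$ \emph{The terms containing $\alpha_{k+1}$ with $k+1<n$.} For $\beta$ as above of degree $n-k-1\geq 1$, we have $\int db^i_k\wedge\beta=0$, and hence $\int\alpha_{k+1}\wedge\beta=0$. By Lemma \ref{l:closed} we may let $\beta\to *\overline{b_{k+1}(p)}$.

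$\bullet$ \emph{The term containing $\alpha_n$, if $n$ is even.} Here $b_n(p)$ is a constant multiple of $dV_0$, so we must show that $\int\alpha_n=0$. Define vector fields $W_i$ by $W_i\,\lrcorner\,dV_i=\delta_i^{-1}b^i_{n-1}$. They are real up to a fixed constant factor. By \eqref{e:weak}, $\nabla^iW_i$ converges weakly in $L^1_{loc}$ to a tensor in $L^2(U)$. Since $U$ has no parallel vector field, neither does any sufficiently large connected compact domain $K$. So $\|W\|_{L^1(K)}\leq C_K\|\nabla^0W\|_{L^1(K)}$ for all vector fields $W$. As in Lemma \ref{l:poincare}, the same holds with $\nabla^i$ in place of $\nabla^0$ for $i$ large. Thus $W_i$ is bounded in $W^{1,1}_{loc}$. A subsequence converges in $L^1_{loc}$ to a vector field $W$ with $\nabla^0W\in L^2(U)$ and $\alpha_n=({\rm div}\,W)\,dV_0$. Now apply Lemma \ref{l:div}.
\end{proof}

\begin{prop}\label{p:invisible}
If $U$ is a special holonomy conifold, then \eqref{e:invisible} holds.
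\end{prop}

\begin{proof}
Suppose not. For a unit vector $q\in P$, consider the closed convex cone
$$\mathcal C_q=\{v\in P:\Re\ip{v}{q}\geq\tfrac9{10}|v|\}.$$
Any two non-zero elements $v,v'$ of $\mathcal C_q$ satisfy $\Re\ip{v}{v'}>0$, because each makes an angle of less than $\pi/4$ with $q$. Finitely many of these cones cover $P$. Put $v_a=\ell\phi_a$. After passing to a subsequence, we can therefore find $q$, a constant $c>0$, and finite index sets $A_i$ such that
$$v_a\in\mathcal C_q\ \text{ and }\ 0<|\mu_a|\leq\epsilon_i\ \text{ for all }a\in A_i,\qquad\sum_{a\in A_i}|v_a|^2\geq c,$$
and such that all these $\mu_a$ have the same sign. Define
$$\xi_i=\sum_{a\in A_i}|v_a|\,\phi_a,\qquad\xi_i^\sharp=\sum_{a\in A_i}\frac{|v_a|}{|\mu_a|}\,\phi_a.$$
Then $D\xi_i^\sharp=\pm\xi_i$, and $c\leq\|\xi_i\|^2\leq C$ by \eqref{e:HS}. Both $\ell\xi_i$ and $\ell\xi_i^\sharp$ lie in $\mathcal C_q$ by convexity. Pairing them with $q$ shows that
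$$|\ell\xi_i|\geq\tfrac9{10}c,\qquad|\ell\xi_i^\sharp|\geq\tfrac9{10}c/\epsilon_i.$$

Let $\psi_i=\xi_i^\sharp/|\ell\xi_i^\sharp|$. Along a subsequence, $\ell\psi_i$ converges to a unit vector $p\in\mathcal C_q$. Moreover $0<\delta_i=\|D\psi_i\|\leq C\epsilon_i$ and $D\psi_i/\delta_i=\pm\xi_i/\|\xi_i\|$. Since $\|D\xi_i\|\leq\epsilon_i\|\xi_i\|$, Lemma \ref{l:poincare} shows that a further subsequence of $\xi_i/\|\xi_i\|$ converges in $L^2_{loc}(U)$ to a non-zero parallel spinor $p'\in\mathcal C_q$. Proposition \ref{p:key} now gives ${\rm Vol}(U)\,\Re\ip{p'}{p}=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If the theorem fails, then there are counterexamples $(M_i,g_i)$ for an exhaustion $K_i$ of $U$ and for $\epsilon=1/i$. This is the setting of Section \ref{ss:almost}. Proposition \ref{p:invisible} and Lemma \ref{l:reduction} give a contradiction. A metric with a non-zero parallel spinor is Ricci-flat.
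\end{proof}

\begin{proof}[Proof of Corollary \ref{c:nodal}]
By \cite[Corollary 1.5]{HS}, the metric on $U=X^{reg}$ is asymptotic to the Stenzel cone at each node. The variety $X$ is simply connected by the Lefschetz theorem. The link of a node is the Stiefel manifold of $2$-frames in $\R^{m+1}$, which is simply connected for $m\geq 3$. So $U$ is simply connected by van Kampen's theorem.

A parallel $1$-form on $U$ would thus be the differential of a bounded harmonic function, and it would vanish by \eqref{e:cutoff} and integration by parts. The $\SU(m)$-structure gives a parallel pure spinor, whose stabilizer is $\SU(m)$. Hence $U$ is a special holonomy conifold with $G\subset\SU(m)$ and $H^1(U;\Z_2)=0$.

Finally, if Ricci-flat manifolds of dimension $2m$ converge to $X$ in the Gromov-Hausdorff sense, then they converge smoothly on compact subsets of $U$ \cite{An,CC}. Now apply Theorem \ref{t:main}.
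\end{proof}

\section{Non-isolated singularities}\label{s:general}

When the singular set has positive dimension, a parallel form can have non-zero periods on it, and Lemma \ref{l:closed} fails. We will instead pull back closed forms by Lipschitz maps that are defined on all of $M_i$. The Ricci bound ensures that the part of $M_i$ near the singular set contributes little.

Throughout this section we assume the hypotheses of Theorem \ref{t:limit}. We use the following facts about non-collapsed limits with bounded Ricci curvature \cite{An,CC,CN}. The volumes of the $M_i$ converge to the volume of $X$. The regular set of $X$ is a connected open manifold, and its complement has Minkowski codimension at least $4$. On the regular set the metrics converge in $C^{1,\alpha}_{loc}$, by means of embeddings compatible with the Gromov-Hausdorff convergence. In cases (b) and (c) the codimension bound provides cut-off functions as in \eqref{e:cutoff}.

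In case (a), let $\omega$ be the singular Calabi-Yau metric. We use the following facts.

$\bullet$ $\omega$ is smooth on $U$ and has bounded local potentials \cite{EGZ}.

$\bullet$ $\omega$ dominates a positive multiple of the Fubini-Study metric \cite[Theorem 1.1]{CCHSTT}.

$\bullet$ $U$ has cut-off functions as in \eqref{e:cutoff}; see \cite[Section 2.1]{Sz}.

$\bullet$ The completion of $(U,\omega)$ is a non-collapsed ${\rm RCD}(0,2m)$ space homeomorphic to $X$, in which $U$ has full measure \cite{GSS}.

So in all cases we are in the setting of Section \ref{ss:almost}, and $U$ has full measure. To see that the spin condition is automatic if $H^1(U;\Z_2)=0$, note that $H^1(K;\Z_2)$ is finite for every compact domain $K$. So the induced spin structures converge, along a subsequence of any given subsequence, to a spin structure on $U$.

\subsection{Closed forms across the singular set}

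\begin{defi}\label{d:tame}
A parallel form $\gamma$ on $U$ is \emph{tame} if $\gamma=F^*\beta+d\theta$. Here $F:X\to\R^N$ is Lipschitz and is smooth on $U$, the form $\beta$ is smooth and closed on a neighborhood of $F(X)$, and $\theta$ is a bounded smooth form on $U$.
\end{defi}

\begin{lem}\label{l:tame}
In case {\rm (a)} every power of $\omega$ is tame. In case {\rm (b)} every parallel form is tame.
\end{lem}

\begin{proof}
(a) Embed $X$ in a projective space by a multiple of the polarization, and embed the projective space in $\R^N$. Call the composition $F$. Let $\beta$ be the appropriate multiple of the Fubini-Study form, pulled back to a tubular neighborhood. Then $\omega=F^*\beta+dd^cf$ with $f$ bounded. Since $0\leq F^*\beta\leq C\omega$, the map $F$ is Lipschitz and $\Delta f$ is bounded on $U$.

Integration by parts against cut-off functions shows that $df\in L^2$ and that $f$ lies in the domain of the Laplacian of $X$. On an ${\rm RCD}(0,2m)$ space the heat flow satisfies $|\nabla H_tu|\leq(2t)^{-1/2}\sup|u|$ \cite{AGS}. Writing $f=H_1f-\int_0^1H_t\Delta f\,dt$, we conclude that $|df|$ is bounded. Hence, for $j\geq 1$,
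$$\omega^j=F^*\beta^j+d\Big(d^cf\wedge\sum_{l=0}^{j-1}\omega^l\wedge F^*\beta^{j-1-l}\Big)$$
is tame. Constants are trivially tame.

(b) Local invariant polynomials and cut-off functions give an injective map $F:X\to\R^N$ that is smooth in the orbifold sense. A parallel form $\gamma$ on $U$ extends to a smooth closed orbifold form, so it defines a class in $H^*(X;\R)$. By the continuity of \v Cech cohomology, this class is the restriction of a class on a neighborhood of $F(X)$. Let $\beta$ represent the latter. By the de Rham theorem for orbifolds, $\gamma-F^*\beta=d\theta$ for a smooth orbifold form $\theta$.
\end{proof}

\begin{lem}\label{l:transplant}
Let $\gamma$ be tame. Let $\gamma_i$ be uniformly bounded forms on $M_i$ that converge to $\gamma$ in $L^2_{loc}(U)$. Then the $L^2$ distance from $\gamma_i$ to the space of weakly closed forms on $M_i$ tends to $0$.
\end{lem}

\begin{proof}
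Fix $\eta>0$. Since $\theta$ and $d\theta$ are bounded, there is a cut-off function $\chi$ with $\|d(\chi\theta)-d\theta\|<\eta$. Let $K\subset U$ be a compact domain containing ${\rm supp}\,\chi$, and let $L$ be the Lipschitz constant of $F$.

For $i$ large, $d_X(x,y)\leq 2d_{M_i}(x,y)$ for all $x,y\in K$. For nearby points this follows from the convergence of the metric tensors, and for distant points from the Gromov-Hausdorff convergence. Extending each component separately, we extend $F|_K$ to a map $F_i:M_i\to\R^N$ with Lipschitz constant $2L\sqrt N$.

If $K$ is sufficiently dense in $X$, then for $i$ large $F_i(M_i)$ lies in a fixed compact subset of the domain of $\beta$. So $F_i^*\beta$ is a weakly closed form on $M_i$, bounded independently of $i$ and $K$. The closed forms $\beta_i=F_i^*\beta+d(\chi\theta)$ satisfy
$$\limsup_{i\to\infty}\|\gamma_i-\beta_i\|\leq\eta+C\,{\rm Vol}(X\setminus K)^{1/2},$$
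by the convergence of the volumes. Now let $K$ exhaust $U$, and then let $\eta\to 0$.
\end{proof}

\subsection{A uniform gap in the Dirac spectrum}

\begin{prop}\label{p:gap}
There is no subsequence along which $M_i$ has a non-zero Dirac eigenvalue $\mu_i$ with $\mu_i\to 0$.
\end{prop}

\begin{proof}
Suppose there is, and let $\psi_i$ be corresponding eigenspinors with $\|\psi_i\|=1$. They are uniformly bounded by \eqref{e:moser}, and $\|\nabla\psi_i\|\leq C|\mu_i|$ by \eqref{e:coercive}. By Lemma \ref{l:poincare} we may assume that $\psi_i\to p\in P$ in $L^2_{loc}(U)$. Since the volumes converge, a uniformly bounded sequence that tends to $0$ in $L^2_{loc}(U)$ also tends to $0$ in $L^2(M_i)$.

In case (c), one chiral component of $p$ vanishes, so the same component of $\psi_i$ tends to $0$ in $L^2(M_i)$. But the two components of an eigenspinor with non-zero eigenvalue have equal norms, a contradiction. This also settles case (a) for $m$ even, since the two parallel spinors of an $\SU(m)$-structure then have the same chirality.

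In the remaining cases $U$ has no parallel vector field. So $b_1(p)=0$, and $\|b_1(\psi_i)\|\to 0$. Hence the last term of \eqref{e:integrated} is $o(|\mu_i|)$.

Next let $k$ be odd, and consider the parallel form $\gamma=*\overline{b_{k+1}(p)}$. In case (b) it is tame by Lemma \ref{l:tame}. In case (a) with $m$ odd, it is an $\SU(m)$-invariant form of even degree. It is therefore a multiple of a power of $\omega$, and again tame. Lemma \ref{l:transplant}, applied to $\gamma_i=*\overline{b_{k+1}(\psi_i)}$, gives closed forms $\beta_i$ on $M_i$ with $\|\gamma_i-\beta_i\|\to 0$. By Stokes' theorem and \eqref{e:B},
$$\left|\int\ip{db_k(\psi_i)}{b_{k+1}(\psi_i)}\right|=\left|\int db_k(\psi_i)\wedge(\gamma_i-\beta_i)\right|\leq C|\mu_i|\,\|\gamma_i-\beta_i\|=o(|\mu_i|).$$
Finally $\int|\psi_i|^4\geq{\rm Vol}(M_i)^{-1}$, which is bounded below. So \eqref{e:integrated} reads $|\mu_i|=o(|\mu_i|)$, a contradiction.
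\end{proof}

\begin{proof}[Proof of Theorem \ref{t:limit}]
By Proposition \ref{p:gap}, the sum in \eqref{e:invisible} is empty for $i$ large. Now apply Lemma \ref{l:reduction}.
\end{proof}

\begin{rmk}\label{r:tame}
The proof applies to every non-collapsed limit whose regular set has a parallel spinor and no parallel vector field, provided that all its parallel forms are tame.
\end{rmk}

\section{Discussion}\label{s:discussion}

We expect that the conclusion of Theorem \ref{t:limit} holds with no hypothesis on the singularities. Equivalently, on closed Ricci-flat spin manifolds with bounded diameter and volume bounded below, the non-zero Dirac eigenvalues should be bounded away from zero. We have not proved this. The main open cases are general limits in dimensions $6$ and $7$. By Remark \ref{r:tame}, what is missing is a form of the de Rham theorem for parallel forms on Einstein limit spaces. Theorem \ref{t:gap} does not supply it, because we do not expect $\nu$ to stay bounded below along degenerations.

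Our results say nothing about manifolds that are not spin, or whose spin structure restricts to one without parallel spinors. Page's proposal to desingularize $T^4/\Z_2$ using both orientations \cite{BK} lies outside their scope. For a nodal quintic the smooth part has only one spin structure. So a Ricci-flat manifold of generic holonomy close to it would have to be non-spin, with the obstruction coming from the regions that replace the nodes. We do not know whether a non-spin complete Ricci-flat manifold asymptotic to the node exists.

Finally, the $C^1$ closeness in Theorem \ref{t:main} was used only to compare the two spin connections. It would be interesting to know whether $C^0$ closeness is enough.

\end{document}
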